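\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}

\title[Global controllability for KdV]{Small-time global controllability of the
initial-boundary value problem for the Korteweg-de Vries equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Korteweg-de Vries equation on a line segment can be steered
from any $L^2$ state to any other, in any prescribed time, by its boundary data
alone. Either one of the two Dirichlet data may be kept equal to zero. The proof
rests on Lyapunov functionals, obtained from the Miura transform, which drive
solutions of arbitrary size to a stationary boundary layer.
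\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the Korteweg-de Vries (KdV) equation on a line segment,
driven through its endpoints:
\begin{equation}\label{E:ibvp}
\left\{
\begin{aligned}
&\partial_tu+\partial_x^3u+b\,\partial_xu+u\partial_xu=0
   &&\text{for }(x,t)\in(0,L)\times(0,T)\\
&u(0,t)=f(t)&&\text{for }t\in(0,T)\\
&u(L,t)=g_1(t),\quad\partial_xu(L,t)=g_2(t)&&\text{for }t\in(0,T)\\
&u(x,0)=\phi(x)&&\text{for }x\in(0,L)
\end{aligned}
\right.
\end{equation}
Here $b$ is a real constant. The case $b=0$ is the line segment problem of
\cite{Hol06}, and $b=1$ is the usual model for long waves in a channel. The
natural spaces for the data are $\phi\in H^s$, $f,g_1\in H^{(s+1)/3}$ and
$g_2\in H^{s/3}$. Local well-posedness in this scale was proved in \cite{BSZ03}
for $s\ge0$, and in \cite{Hol06} for $-\frac34<s<\frac32$, $s\ne\frac12$. We work
at $s=0$, that is, with
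\begin{equation}\label{E:data}
\phi\in L^2(0,L),\qquad f,g_1\in H^{1/3}(0,T),\qquad g_2\in L^2(0,T).
\end{equation}

Well-posedness says that the boundary data determine the wave. We ask the
converse question: which waves can the boundary data produce, and how quickly?
For small waves the answer comes from the linear equation, whose high frequencies
cross the segment arbitrarily fast. For large waves and short times the
linearization gives no information. Indeed, for the viscous Burgers equation there
are states that cannot be brought to rest in a short time, even when both
endpoints are controlled \cite{GI07}.

All functions are real-valued. Let
$X_T=C([0,T];L^2(0,L))\cap L^2(0,T;H^1(0,L))$.

\begin{definition}\label{D:sol}
A function $u\in X_T$ is a \emph{solution} of \eqref{E:ibvp}, \eqref{E:data} if
$u(\cdot,0)=\phi$, $u(0,\cdot)=f$, $u(L,\cdot)=g_1$, and there is
$g_0\in L^2(0,T)$, the trace of $u_x$ at $x=0$, such that
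\begin{align*}
\Big[\int_0^Lu\varphi\,dx\Big]_{t=0}^{T}
={}&\iint\big(u\varphi_t+(bu+\tfrac12u^2)\varphi_x-u_x\varphi_{xx}\big)\,dx\,dt\\
&+\int_0^T\big(g_2\varphi_x(L,t)-g_0\varphi_x(0,t)\big)\,dt
\end{align*}
for all smooth $\varphi$ that vanish at $x=0$ and $x=L$.
\end{definition}

The data determine at most one solution, by the energy identity \eqref{E:lin}
below applied to the difference of two solutions. We prove the following.

\begin{theorem}\label{T:main}
Let $b\in\mathbb R$, $L>0$, $T>0$, and let $\phi,\phi_T\in L^2(0,L)$ be
arbitrary.
\begin{enumerate}
\item[(a)] There are $g_1\in H^{1/3}(0,T)$ and $g_2\in L^2(0,T)$ such that
\eqref{E:ibvp} with $f=0$ has a solution with $u(\cdot,T)=\phi_T$.
\item[(b)] There are $f\in H^{1/3}(0,T)$ and $g_2\in L^2(0,T)$ such that
\eqref{E:ibvp} with $g_1=0$ has a solution with $u(\cdot,T)=\phi_T$.
\end{enumerate}
\end{theorem}

What is new is that the states may be large, the time may be short, and no force
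acts inside the segment. The earlier literature is surveyed in \cite{RZ09} and
\cite{Cer14}, where global controllability is among the open problems. To our
knowledge the statement was open even with all three boundary data free.

We recall the nearest results. Local exact controllability by $g_2$ was proved in
\cite{Ros97} for $L$ outside a discrete set of critical lengths. The critical
lengths are treated in \cite{CC04}, \cite{CC09} and \cite{CKN24}. Local results
for other choices of controls are in \cite{Zha99}, \cite{Ros04} and \cite{GG08},
and \cite{CG24} studies control on half-lines starting from the theory of
\cite{Hol06}. For large states, \cite{LRZ10} obtains controllability on the circle
by a localized force, in a time that depends on the size of the states. The
closest result is that of Chapouly \cite{Cha09}, who proves global exact
controllability in any time with four controls: $f$, $g_1$, $g_2$, and a force
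$a(t)$ acting on the whole segment. Theorem \ref{T:main} removes the force and one
of the three boundary controls. We do not treat the case $g_2=0$ or the case of a
single control, and we make no attempt to bound the size of the controls.

Several ideas are borrowed. Passing through a large reference solution is Coron's
return method \cite{Cor07}, and \cite{Cha09} uses the force to create a large
drift for this purpose. The Miura transform \cite{Miu68}, whose range is described
in \cite{KPST05}, was combined with weighted estimates of the type of \cite{Kat83}
by Buckmaster and Koch \cite{BK15}. Our equation for a Dirichlet eigenvalue is a
version of Dubrovin's \cite{Dub75}. Lemma \ref{L:poly} follows the energy argument
of \cite{BW83}, and Proposition \ref{P:local} uses Russell's principle
\cite{Rus78} that forward and backward decay imply controllability.

\section{Overview}\label{S:overview}

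We first normalize the equation. Replace $u$ by $-\frac16u-\frac b4$ and put
$d=-b/2$. The equation becomes
\begin{equation}\label{E:d}
u_t+u_{xxx}+du_x=6uu_x ,
\end{equation}
and the boundary value $0$ becomes $d/2$. A solution on the segment, in the sense
of Definition \ref{D:sol}, is called a \emph{left trajectory} if $u(0,t)=d/2$ for
all $t$, and a \emph{right trajectory} if $u(L,t)=d/2$ for all $t$. Left
trajectories can be concatenated, because a piecewise $H^{1/3}$ function belongs
to $H^{1/3}$. The \emph{reflection} $u(x,t)\mapsto u(L-x,T-t)$ exchanges left and
right trajectories. Hence the two parts of Theorem \ref{T:main} are equivalent,
and we must join two given states by a left trajectory of duration $T$.

For a large parameter $\kappa$, the scaling
$u\mapsto\kappa^{-2}u(x/\kappa,t/\kappa^3)$ turns \eqref{E:d} into
\begin{equation}\label{E:kdv}
u_t+u_{xxx}+\delta u_x=6uu_x,
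\end{equation}
with drift, length and time
$$\delta=d/\kappa^2,\qquad \ell=\kappa L,\qquad \tau=\kappa^3T .$$
The boundary value becomes $\delta/2$, and a state $\phi$ becomes
$\phi_\kappa(x)=\kappa^{-2}\phi(x/\kappa)$. Since $\tau$ is much larger than
$\ell^2$, a gain $e^{-c\tau}$ outweighs a loss $e^{C\ell}$ or $e^{C\ell^2}$.

We next define the reference solution. For small $|\delta|$, let
$r=\sqrt{6-\delta}$ and define $s(x)$ and $u_*(x)$ for $x\ge0$ by
\begin{equation}\label{E:layer}
2s'=r^2-s^2,\qquad s(0)=2,\qquad u_*=1-s'.
\end{equation}
Then $s''=-ss'$ and $s'''=r^2s'-3(s')^2$. Thus $s$ is increasing and concave, with
$2\le s<r<\frac52$ and $0<s'\le1-\delta/2$. Moreover
$u_*''+\delta u_*-3u_*^2=\delta-3$, so $u_*$ is a stationary solution of
\eqref{E:kdv}. It is increasing and concave, $u_*(0)=\delta/2$, and
$u_*=1+O(e^{-rx})$. We call $u_*$ the \emph{boundary layer}.

On the background $u=1$ all linear waves move to the left, with speed at least
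$6-\delta$. Only a soliton can move against this current. The Miura transform
turns this observation into a Lyapunov functional that is valid for perturbations
of any size. The proof then has four parts.
\begin{enumerate}
\item A right trajectory takes any regular state to within $e^{-c\tau}$ of
$u_*(\ell-\cdot)$. Here the current leaves through the controlled end.
\item A left trajectory takes $\phi$ to within $e^{-c\tau}$ of $u_*$, provided
that the solution of $\psi''=\phi\psi$, $\psi(0)=0$, $\psi'(0)=1$ has no other
zero.
\item The zeros of $\psi$ cannot leave through $x=0$, and must be expelled
through the other end. The current presses them against $x=0$, which produces a
fast soliton. When the current is switched off, this soliton carries a zero out
of the segment.
\item Any two states within $e^{-C\ell}$ of $u_*$ are joined by a left trajectory.
\end{enumerate}

The solutions we need are constructed in \S\ref{S:N}, and the Miura transform is
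discussed in \S\ref{S:miura}. The estimates are collected in \S\ref{S:est}. Part
(1) is proved in \S\ref{S:right}, parts (2) and (3) in \S\ref{S:left}, and part
(4) and the theorem in \S\ref{S:segment}.

\section{Notations and existence of solutions}\label{S:N}

The letters $c$ and $C$ denote positive constants that do not depend on $\kappa$.
They are \emph{absolute} if they do not depend on $L$, $T$, $d$ or the states
either. We write $\|\cdot\|$ for the $L^2_x$ norm. In this section only, the
constants may depend on all the data of the problem.

Let $I=(0,\ell)$ with $0<\ell\le\infty$. Put $\|w\|_j=\|e^xw\|_{H^j(I)}$, let
$\cH^j$ be the corresponding space, and let
$\cX_T=C([0,T];\cH^0)\cap L^2(0,T;\cH^1)$. Consider
\begin{equation}\label{E:w}
\left\{
\begin{aligned}
&w_t+w_{xxx}=\partial_xF+g\\
&w(0,t)=0,\quad\text{and}\quad w(\ell,t)=w_x(\ell,t)=0\ \text{ if }\ell<\infty .
\end{aligned}
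\right.
\end{equation}
With these boundary conditions, $-\partial_x^3$ and its adjoint are dissipative in
$L^2(I)$, so $-\partial_x^3$ generates a contraction semigroup (see \cite{Ros97}).
For a smooth weight $\omega(x)$, integration by parts gives
\begin{equation}\label{E:lin}
\begin{aligned}
\frac d{dt}\int\omega w^2&+\omega(0)w_x(0,t)^2+3\int\omega'w_x^2\\
&=\int\omega'''w^2-2\int(\omega w)_xF+2\int\omega wg .
\end{aligned}
\end{equation}
Take $\omega=e^{2x}$. (On the half-line, one first uses bounded approximations of
this weight to see that solutions with smooth compactly supported data decay.) By
density, for $w(0)\in\cH^0$ and $F,g\in L^2\cH^0$ the problem \eqref{E:w} has a
unique solution in $\cX_T$. It satisfies \eqref{E:lin} and
\begin{equation}\label{E:linest}
\|w\|_{\cX_T}+\|w_x(0,\cdot)\|_{L^2_t}
\le C\big(\|w(0)\|_0+\|F\|_{L^2\cH^0}+\|g\|_{L^2\cH^0}\big).
\end{equation}
By iteration, the same holds if a term $a(x)w$, with $a$ bounded, is added to $F$.

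\begin{lemma}\label{L:exist}
Let $F=a_1w+a_2w^2+a_3w^3$, where $a_1,a_2$ and their first derivatives are
bounded continuous functions of $(x,t)$. Assume either that $a_3=2$, or that
$a_3=0$ and $a_2$ is constant. Let $g\in C^1([0,\infty);\cH^0)$ and $w_0\in\cH^0$.
\begin{enumerate}
\item[(a)] Problem \eqref{E:w} with $w(0)=w_0$ has a solution that lies in $\cX_T$
for every $T$.
\item[(b)] If $w_0\in\cH^3$ satisfies the boundary conditions, then
$w\in C([0,T];\cH^3)$ and $w_t\in\cX_T$.
\item[(c)] If $\ell<\infty$, then $w(t)\in H^3(I)$ for every $t>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $[w]=\|e^xw\|_{L^6_{x,t}}$. By the Gagliardo-Nirenberg inequality,
$[w]\le C\|w\|_{\cX_T}$. Also
$$\|F(w)-F(\tilde w)\|_{L^2\cH^0}
\le C\big(T^{1/2}\|w-\tilde w\|_{\cX_T}+([w]^2+[\tilde w]^2)[w-\tilde w]\big).$$
The solution $w^0$ with $F=0$ has $[w^0]\to0$ as $T\to0$. Hence \eqref{E:linest}
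gives a contraction on a small ball about $w^0$ in $\cX_T$, for small $T$. If the
$\cX$ norm stays bounded up to a time $T^*$, then $F\in L^2(0,T^*;\cH^0)$, so $w$
is continuous up to $T^*$ and can be continued.

It remains to bound the norm. If $a_3=2$, the nonlinear terms in \eqref{E:lin}
with $\omega=e^{2x}$ equal $-3\int\omega'w^4+O(\int\omega(w^2+|w|^3))$, which is at
most $C\|w\|_0^2$. If $a_3=0$, the choice $\omega=1$ bounds $\|w\|$. We then take
$\omega=e^{2x}$ and use
$\int e^{2x}|w|^3\le\|w\|\,\|e^xw\|_{L^4}^2\le\epsilon\|w\|_1^2+C_\epsilon\|w\|_0^2$.

(b) The difference quotient $z=(w(t+\epsilon)-w(t))/\epsilon$ solves a linear
problem of the form \eqref{E:w}. Since
$\|w\|_{L^\infty_x}^4\le C\|w\|_0^2\|w\|_1^2$ is integrable in time,
\eqref{E:lin} gives
\begin{equation}\label{E:dq}
\frac d{dt}\|z\|_0^2+c\|z\|_1^2\le B(t)(1+\|z\|_0^2),
\end{equation}
with $B$ bounded in $L^1(0,T)$ uniformly in $\epsilon$. In the same way,
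$y=w-w_0$ satisfies $\frac d{dt}\|y\|_0^2\le B\|y\|_0^2+C\|y\|_0+Ct^2$, so that
$\|z(0)\|_0\le C$. Thus $z$ is bounded in $\cX_T$. Its weak limit $w_t$ solves
\eqref{E:w} with right-hand side in the class of \eqref{E:linest}, and therefore
lies in $\cX_T$. In particular $w\in C\cH^1$, and the equation gives
$w\in C\cH^3$.

(c) By the equation, $z$ is bounded in $L^2(0,T;H^{-2}(I))$. Interpolation gives
$$3t^2\|z\|_0^2\le Ct^2\|z\|_1^{4/3}\|z\|_{H^{-2}}^{2/3}
\le\tfrac c2t^3\|z\|_1^2+C\|z\|_{H^{-2}}^2 .$$
Multiplying \eqref{E:dq} by $t^3$, we find that $z$ is bounded in $\cX$ away from
$t=0$. We conclude as in (b).
\end{proof}

Let $M\in\{0,1\}$, and suppose that $u_0-M\in\cH^3(0,\infty)$ and
$u_0(0)=\delta/2$. Applying the lemma to $w=u-u_0$, we obtain a global solution of
\eqref{E:kdv} on $x>0$ with
$$u(\cdot,0)=u_0,\qquad u(0,t)=\del/2,\qquad u-M\in C\cH^3,\qquad u_t\in\cX_T$$
for all $T$. We call it a \emph{half-line solution with background $M$}. Its
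restriction to any segment $(0,\ell)$ is a left trajectory.

\section{The Miura transform and the Lax pair}\label{S:miura}

We shall use the modified KdV equation with drift $\alpha$,
\begin{equation}\label{E:mkdv}
v_t+v_{xxx}+\alpha v_x=6v^2v_x .
\end{equation}
If $\lambda\in\mathbb R$ and $v$ solves \eqref{E:mkdv} with
$\alpha=\delta-6\lambda$, then $u=v_x+v^2+\lambda$ solves \eqref{E:kdv}. Indeed,
applying $\partial_x+2v$ to \eqref{E:mkdv} gives \eqref{E:kdv}.

To go in the opposite direction, let $u$ be a half-line solution with background
$M$, and consider
\begin{equation}\label{E:schr}
-\psi_{xx}+u\psi=\lambda\psi .
\end{equation}
The \emph{Dirichlet solution} $\psi$ is the solution with $\lambda=0$,
$\psi(0,t)=0$ and $\psi_x(0,t)=1$. For $\lambda\le M$ and $k=\sqrt{M-\lambda}$, the
\emph{Jost solution} $\Psi$ at level $\lambda$ is the solution with
\begin{equation}\label{E:jost}
\Psi(x,t)=e^{-kx+k(\delta-2M-4\lambda)t}\big(1+O(e^{-x})\big)
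\qquad\text{as }x\to\infty .
\end{equation}
It is obtained from the usual Volterra equation. It is analytic in $\lambda<M$,
and it is $C^1$ in $t$ because $u_t\in C\cH^0$. The function $\Psi_x/\Psi+k$ and
its first two $x$-derivatives are $O(e^{-x})$. All such bounds are uniform on
bounded time intervals.

\begin{lemma}\label{L:lax}
The Jost and Dirichlet solutions satisfy
\begin{align}
\Psi_t&=(2u+4\lambda-\delta)\Psi_x-u_x\Psi,\label{E:lax}\\
\psi_t&=(2u-\delta)\psi_x-\big(u_x+u_x(0,t)\big)\psi .\label{E:lax0}
\end{align}
Moreover:
\begin{enumerate}
\item[(a)] Away from their poles, $\Psi_x/\Psi$ and $\psi_x/\psi$ solve
\eqref{E:mkdv} with $\alpha=\delta-6\lambda$ and $\alpha=\delta$, respectively.
\item[(b)] The number of zeros of $\psi(\cdot,t)$ in $(0,\infty)$ does not depend
on $t$.
\item[(c)] If $\psi_x/\psi\to M$ as $x\to\infty$ at time $0$, then at all times
$\psi_x/\psi-M$ and its first two $x$-derivatives are $O(e^{-x})$.
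\item[(d)] If $\lambda<0$ and $\Psi(\cdot,0)$ has a positive zero, then there is a
curve $y(t)>0$ of zeros of $\Psi$ for which $\int_{y(t)}^\infty\Psi^2\,dx$ is
nonincreasing.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varphi$ be a $C^1$ family of solutions of \eqref{E:schr}, and let
$Z=\varphi_t-(2u+4\lambda-\delta)\varphi_x+u_x\varphi$. Direct differentiation
gives Lax's identity \cite{Lax68}
$$Z_{xx}-(u-\lambda)Z=(u_t+u_{xxx}+\delta u_x-6uu_x)\varphi=0 .$$
For $\varphi=\Psi$ we have $e^{kx}Z\to0$ at infinity, so $Z=0$. For $\varphi=\psi$
the boundary condition $2u(0,t)=\delta$ gives $Z(0,t)=0$ and
$Z_x(0,t)=-u_x(0,t)$, so $Z=-u_x(0,t)\psi$.

(a) If $v=\Psi_x/\Psi$, then $u=v_x+v^2+\lambda$, and \eqref{E:lax} becomes
$$\partial_t\log|\Psi|=2v^3-(\delta-6\lambda)v-v_{xx}.$$
Now differentiate in $x$. The argument for $\psi$ is the same.

(b) By \eqref{E:lax0}, the zeros are transported by the flow of
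$\dot x=\delta-2u(x,t)$. This vector field is bounded and Lipschitz in $x$, and it
vanishes at $x=0$.

(c) At $\lambda=0$, \eqref{E:lax} gives $\Psi_t(0,t)=-u_x(0,t)\Psi(0,t)$. Hence
$\psi$ is proportional to $\Psi$ either at all times or at none. If $M=0$, the
hypothesis says that $\psi$ is not a growing solution, once we know that it is
eventually constant or $O(1)$; this is how (c) will be used, and then the first
alternative holds. If $M=1$, the second alternative holds, and for large $x$ the
function $\psi$ is a nonzero multiple of $\Psi\int^x\Psi^{-2}$. The claim follows
from \eqref{E:jost} in both cases.

(d) Let $y$ solve $\dot y=\delta-2u(y,t)-4\lambda$, starting at the given zero. At
$x=0$ this vector field equals $-4\lambda>0$, so $y$ stays positive. By
\eqref{E:lax}, $\Psi(y(t),t)=0$. By \eqref{E:schr} and \eqref{E:lax},
\begin{equation}\label{E:flux}
\partial_t\Psi^2=\partial_xj,\qquad j=(8\lambda-2u-\delta)\Psi^2+4\Psi_x^2 .
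\end{equation}
Hence $\frac d{dt}\int_y^\infty\Psi^2=-4\Psi_x(y,t)^2\le0$.
\end{proof}

In part (c) with $M=0$, the hypothesis is always to be understood in the strong
sense used in the proof: $\psi(\cdot,0)$ is constant for large $x$.

Now let $M=1$ and suppose that $\psi$ has a positive zero. The operator
$-\partial_x^2+u$ on $(0,\infty)$, with the Dirichlet condition, has essential
spectrum $[1,\infty)$. By Sturm's theorem its lowest eigenvalue $\mu(t)$ is
negative. Let $\theta>0$ be the corresponding eigenfunction with $\|\theta\|=1$,
and put
$$\gamma(t)=\theta_x(0,t)^2,\qquad m(t)=\int_0^\infty x\,\theta^2\,dx .$$

\begin{lemma}\label{L:ground}
We have $\dot\mu=4\gamma\mu$ and
$\dot m\le\delta-6\mu-6\|\theta_x\|^2+4\gamma m$.
\end{lemma}

\begin{proof}
Differentiating \eqref{E:schr} in $\lambda$ gives
\begin{equation}\label{E:wr}
\Psi\,\partial_\lambda\Psi_x-\Psi_x\,\partial_\lambda\Psi=\int_x^\infty\Psi^2 .
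\end{equation}
We evaluate everything at $\lambda=\mu(t)$, where $\Psi(0,t)=0$, and put
$J=\|\Psi\|^2$. At $x=0$ we have $\partial_\lambda\Psi=-J/\Psi_x$ by \eqref{E:wr},
and $\Psi_t=4\mu\Psi_x$ by \eqref{E:lax}. By the implicit function theorem, $\mu$
is $C^1$ and $\dot\mu=4\mu\Psi_x(0,t)^2/J=4\gamma\mu$.

Let $p=\partial_\lambda\Psi/\Psi$, which is increasing in $x$ by \eqref{E:wr}, and
write $\langle a\rangle=\int a\,\theta^2$. By \eqref{E:flux}, the total time
derivative of $J$ satisfies $\dot J/J=-4\gamma+2\dot\mu\langle p\rangle$. Since
$\theta^2=\Psi^2/J$,
$$\dot m=-J^{-1}\int j+4\gamma m
+2\dot\mu\big(\langle xp\rangle-\langle x\rangle\langle p\rangle\big).$$
The last term is nonpositive, because $\dot\mu\le0$ and two increasing functions
have nonnegative covariance. Finally, $\int u\theta^2=\mu-\|\theta_x\|^2$ gives
$J^{-1}\int j=6\mu-\delta+6\|\theta_x\|^2$.
\end{proof}

The boundary layer is itself a half-line solution with background $1$. For
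$u=u_*$, the functions $e^{\pm kx}(s\mp2k)$ solve \eqref{E:schr} with
$\lambda=1-k^2$. Thus its Dirichlet solution $\psi_*$ is a multiple of $e^x(s-2)$,
and its Jost solution is a multiple of $e^{-kx}(s+2k)$. By Lemma \ref{L:lax}(a),
\begin{equation}\label{E:h}
h_D=1+\frac{s'}{s-2}\qquad\text{and}\qquad h_J=-k+\frac{s'}{s+2k}
\end{equation}
are stationary solutions of \eqref{E:mkdv}, with $\alpha=\delta$ and
$\alpha=\delta+6(k^2-1)$ respectively. They satisfy $h_D'+h_D^2=u_*$ and
$h_J'+h_J^2=u_*+k^2-1$.

\section{Estimates}\label{S:est}

\subsection{Weighted estimates for the modified equation}

Let $v$ solve \eqref{E:mkdv}, let $h(x,t)$ be a comparison function, and put
$w=v-h$ and $\mathcal R=h_t+h_{xxx}+\alpha h_x-6h^2h_x$. Then
\begin{equation}\label{E:diff}
w_t+w_{xxx}=\partial_x\big((6h^2-\alpha)w+6hw^2+2w^3\big)-\mathcal R .
\end{equation}
Let $\omega>0$ be a weight with $\omega'>0$, and put $\eta=-\omega h_x/\omega'$.
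Multiplying \eqref{E:diff} by $2\omega w$, we obtain
\begin{equation}\label{E:id}
\partial_t(\omega w^2)+\partial_x\mathcal J
=-3\omega'w_x^2+(\omega'''+\alpha\omega'-\omega'Q)w^2-2\omega w\mathcal R,
\end{equation}
where
\begin{align*}
Q&=3w^2+(8h+4\eta)w+6h^2+12h\eta,\\
\mathcal J&=\omega\big(2ww_{xx}-w_x^2+(\alpha-6h^2-8hw-3w^2)w^2\big)
-2\omega'ww_x+\omega''w^2 .
\end{align*}
The following lemma requires no smallness of $w$.

\begin{lemma}\label{L:lyap}
Let $\omega$ be $e^{x/2}$ or $\sinh(x/2)$ on $x>0$. Suppose that $\mathcal R=0$,
$|\alpha|\le\frac1{20}$, $h\ge0.73$ and $0\le\eta\le5h$. Then the right side of
\eqref{E:id} is at most
$$-c\,\omega w^2-c\,(w_x+2hw+w^2)^2,$$
with $c$ absolute.
\end{lemma}

\begin{proof}
The minimum of $Q$ over $w\in\mathbb R$ is
$\frac23h^2+\frac{20}3h\eta-\frac43\eta^2$, which is at least $\frac23h^2$. Also
$Q\ge2w^2-Ch^2$. Since $\frac23(0.73)^2>\frac14+\frac1{20}$, it follows that
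$Q-\frac14-\alpha\ge c(h^2+w^2)$. As $\omega'''=\frac14\omega'$, the right side of
\eqref{E:id} is at most $-c\,\omega'(w_x^2+h^2w^2+w^4)$. Finally,
$\omega'\ge\frac12\max(1,\omega)$.
\end{proof}

The expression $w_x+2hw+w^2$ is the difference of the Miura transforms of $v$ and
$h$.

The next estimate needs no boundary condition. Fix a nondecreasing function
$\chi\in C^3(\mathbb R)$ with $\chi=0$ for $x\le0$, $\chi=x^6$ for small $x>0$, and
$\chi=1$ for $x\ge1$.

\begin{lemma}\label{L:cutoff}
Let $0<a\le\frac12$ and $|\alpha|\le1$, and let $h\in[-2,2]$ be a constant. Suppose
that $v$ solves \eqref{E:mkdv} on $x\ge x_0$, and that $w=v-h$, $w_x$ and $w_{xx}$
are $O(e^{-x})$. Then $E=\int\chi(x-x_0)e^{a(x-x_0)}w^2\,dx$ satisfies
$$\dot E\le a\big(a^2+\alpha-\tfrac12h^2\big)E+C_a ,$$
where $C_a$ depends only on $a$.
\end{lemma}

\begin{proof}
Apply \eqref{E:id} with $\omega=\chi(x-x_0)e^{a(x-x_0)}$. Here $\eta=0$ and
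$Q=3w^2+8hw+6h^2\ge\frac12h^2+\frac1{12}w^2$. For $x\ge x_0+1$, the right side of
\eqref{E:id} is at most $a(a^2+\alpha-\frac12h^2)\omega w^2$. For $x_0<x<x_0+1$, it
exceeds this quantity by at most
$$C(|\omega'''|+\omega'+\omega)w^2-\tfrac1{12}\omega'w^4
\le C\,(|\omega'''|+\omega'+\omega)^2/\omega',$$
which is bounded on that interval.
\end{proof}

\subsection{A polynomial bound}

\begin{lemma}\label{L:poly}
Let $u$ be a half-line solution with background $1$, let $|\delta|\le1$, and
suppose that $\|u_0-1\|_{H^1}^2+\|u_0-1\|_{L^3}^3\le A\kappa$. Then
$\|u(t)\|_{L^\infty}\le C\kappa^2$ for $0\le t\le A\kappa$, where $C$ depends only
on $A$.
\end{lemma}

\begin{proof}
Let $U=u-1$, $\beta=\delta-6$ and $\Phi=U_{xx}+\beta U-3U^2$, so that
$U_t=-\Phi_x$. The boundary value $U_0=U(0,t)=\delta/2-1$ is constant. Therefore
\begin{align*}
\frac d{dt}\int\big(\tfrac12U_x^2-\tfrac\beta2U^2+U^3\big)
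&=-\tfrac12\Phi(0,t)^2,\\
\frac d{dt}\int U^2&=2U_0\Phi(0,t)-U_x(0,t)^2-\beta U_0^2+2U_0^3 .
\end{align*}
Let $P=\sup_{t\le A\kappa}\|U\|^2$. Since
$\|U\|_{L^3}^3\le\frac14\|U_x\|^2+C\|U\|^{10/3}$ and $\beta<0$, the first identity
gives
$$\sup_{t\le A\kappa}\|U_x\|^2+\int_0^{A\kappa}\Phi(0,t)^2\,dt
\le C(\kappa+P^{5/3}).$$
The second then gives $P\le C\kappa+C\kappa^{1/2}(\kappa+P^{5/3})^{1/2}$. Hence
$P\le C\kappa^3$ and $\|U_x\|^2\le C\kappa^5$, so
$\|U\|_{L^\infty}^2\le2\|U\|\|U_x\|\le C\kappa^4$.
\end{proof}

\subsection{Estimates for the linearization at the boundary layer}

Let $V=6u_*-\delta$. Here $X_\tau$ is the space defined in the introduction, taken
on $(0,\ell)\times(0,\tau)$.

\begin{lemma}\label{L:linear}
There are absolute constants $c,C$ with the following property. Let
$|\delta|\le c$ and $2\le\ell<\infty$, put $K=Ce^{\ell}$, and let $W$ be either $V$
or $V(\ell-\cdot)$. Then for every $\tau>0$, the solution $z$ of \eqref{E:w} with
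$F=Wz+G$ and $g=0$ satisfies
$$\|z\|_{X_\tau}\le K\big(\|z(0)\|+\|G\|_{L^2_{x,t}}\big).$$
If $G=0$, then $\|z(t)\|\le Ke^{-ct}\|z(0)\|$.
\end{lemma}

\begin{proof}
By \eqref{E:lin},
$$\frac d{dt}\int\omega z^2+3\int\omega'z_x^2
+\int(\omega'W-\omega W'-\omega''')z^2\le-2\int(\omega z)_xG .$$
Let $0<a\le1$ be small. If $W=V$, take $\omega=a^{-1}\sinh(ax)+a^2$ and
$I_0=(0,1)$. Since $\omega\le x\omega'+a^2$ and $0\le V'\le C$, we have
$$\omega'V-\omega V'\ge\omega'(V-xV'-Ca^2).$$
By the strict concavity of $V$, the function $V-xV'$ is increasing. It equals
$2\delta$ at $x=0$, and it exceeds an absolute constant $c_0>0$ at $x=1$.

If $W=V(\ell-\cdot)$, take $\omega=e^{ax}$ and $I_0=(\ell-1,\ell)$. Then $W'\le0$,
$W\ge2\delta$, and $W\ge c_0$ outside $I_0$. In both cases,
$$\omega'W-\omega W'-\omega'''
\ge\omega'\big(c_0\mathbf 1_{x\notin I_0}-Ca^2-2|\delta|\big).$$
Since $z$ vanishes at one end of $I_0$, we have
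$\int_{I_0}\omega'z^2\le e^a\int_{I_0}\omega'z_x^2$. We now fix $a$ small, and then
take $|\delta|$ small. As $\omega\le C\omega'$, we obtain
$$\frac d{dt}\int\omega z^2+c\int\omega'(z_x^2+z^2)\le C\int\omega'G^2 .$$
Both claims follow, because $\omega$ and $\omega'$ lie between $c$ and $Ce^\ell$.
\end{proof}

\section{The problem with prescribed right endpoint}\label{S:right}

In this section and the next, $T>0$ and $\phi\in H^3(0,L)$ are fixed, and $\kappa$
is taken sufficiently large in terms of them. We use the scaled variables of
\S\ref{S:overview}.

\begin{proposition}\label{P:right}
Suppose that $\phi(L)=d/2$. For all large $\kappa$ there is a right trajectory on
$(0,\ell)$, of duration at most $\tau$, from $\phi_\kappa$ to a state within
$e^{-c\tau}$ of $u_*(\ell-\cdot)$ in $L^2$.
\end{proposition}

\begin{proof}
Let $\nu_0=\|\phi\|_{L^\infty}$. The solution of $\varphi''=(\phi+\nu_0)\varphi$,
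$\varphi(0)=1$, $\varphi'(0)=0$ is positive on $[0,L]$. Put $\nu=\nu_0/\kappa^2$ and
$v_0(x)=\kappa^{-1}(\varphi'/\varphi)(x/\kappa)$. Then
$\phi_\kappa=v_0'+v_0^2-\nu$, and $v_0\in H^4(0,\ell)$ is bounded in $C^3$ uniformly
in $\kappa$.

Let $k=\sqrt{1+\nu}$, $\alpha=\delta+6\nu$ and $h(x)=-h_J(\ell-x)$. By
\eqref{E:h}, $h$ is a stationary solution of \eqref{E:mkdv}, and
$h'+h^2-\nu=u_*(\ell-\cdot)$. The function $q=s'/(s+2k)$ satisfies $0<q\le0.26$ and
$q'=-q(s+q)$. Hence $h\ge0.74$ and $0\le-h'\le0.75$. With $\omega=e^{x/2}$ we get
$0\le\eta\le1.5\le5h$, so Lemma \ref{L:lyap} applies to $h$.

We pass from the boundary values of $v_0$ to those of $h$ in unit time. Let
$\vartheta(t)$ be smooth, with $\vartheta(0)=0$ and $\vartheta=1$ for $t\ge1$, and
put
$$\tilde h=(1-\vartheta)v_0+\vartheta h
+\vartheta(1-\vartheta)\big(v_0(\ell)-h(\ell)\big)^2\sin(x-\ell).$$
The last term is chosen so that, at $x=\ell$,
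\begin{equation}\label{E:bc}
\tilde h_x+\tilde h^2=(1-\vartheta)(v_0'+v_0^2)+\vartheta(h'+h^2)=\delta/2+\nu .
\end{equation}
By Lemma \ref{L:exist}, we can solve \eqref{E:diff}, with $\tilde h$ in place of
$h$, under the boundary conditions of \eqref{E:w} and with $w(0)=0$. Then
$v=\tilde h+w$ solves \eqref{E:mkdv}. We have $v\in CH^3$ and $v_t\in L^2H^1$, and
so $v\in L^2H^4$ by the equation. Thus $u=v_x+v^2-\nu$ solves \eqref{E:kdv} and
belongs to $L^2H^3\cap H^1L^2$. It starts at $\phi_\kappa$, and by \eqref{E:bc} it
is a right trajectory.

Let $E=\int_0^\ell e^{x/2}w^2$. In \eqref{E:id} we have $\mathcal J(\ell,t)=0$ and
$\mathcal J(0,t)\le0$. For $t\le1$, the functions $\tilde h$, $\eta$ and
$\mathcal R$ are bounded uniformly in $\kappa$, so $Q\ge-C$ and
$\dot E\le CE+Ce^{\ell/2}$. Hence $E(1)\le Ce^{\ell/2}$. For $t\ge1$, Lemma
\ref{L:lyap} gives
$$\dot E\le-cE-c\,\|u-u_*(\ell-\cdot)\|^2 .$$
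At some $t\in[\tau-1,\tau]$ we therefore have
$\|u-u_*(\ell-\cdot)\|^2\le CE(\tau-1)\le Ce^{\ell/2-c\tau}$. Since
$\tau/\ell\to\infty$, the proof is complete.
\end{proof}

\section{The problem with prescribed left endpoint}\label{S:left}

Suppose now that $\phi(0)=d/2$. Let $N(\phi)$ be the number of zeros in $(0,L]$ of
the solution of $\psi''=\phi\psi$, $\psi(0)=0$, $\psi'(0)=1$. This number is finite
and is unchanged by scaling.

We begin by extending $\phi$ to the half-line. First extend it to a function in
$H^3(0,L+1)$, and continue $\psi$ accordingly. Choose $L<L_1<L_2<L+1$ so that
$\psi$ has no zero in $(L,L_2]$, and a cutoff $0\le\zeta\le1$ with $\zeta=1$ for
$x\le L_1$ and $\zeta=0$ for $x\ge L_2$. On $x>L$, put
$$v=\zeta\psi'/\psi+(1-\zeta)\kappa,$$
and redefine the extension there to be $v'+v^2$. Let $u_0$ be the result after
scaling, and let $\ell'=\kappa(L+1)$. Then $u_0=\phi_\kappa$ on $(0,\ell)$, and
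\begin{equation}\label{E:ext}
u_0=1\ \text{ for }x\ge\ell',\qquad -C/\kappa\le u_0\le C,\qquad |u_0'|\le C .
\end{equation}
The Dirichlet solution of $u_0$ has exactly $N(\phi)$ positive zeros, and its
logarithmic derivative equals $1$ for $x\ge\ell'$. Throughout this section, $u$ is
the half-line solution with initial value $u_0$ and background $1$.

\subsection{States without zeros}

\begin{proposition}\label{P:left}
Suppose that $N(\phi)=0$. For all large $\kappa$ there is a left trajectory on
$(0,\ell)$, of duration at most $\tau$, from $\phi_\kappa$ to a state within
$e^{-c\tau}$ of $u_*$ in $L^2$.
\end{proposition}

\begin{proof}
By Lemma \ref{L:lax}, $v=\psi_x/\psi$ is finite for all $x>0$ and $t\ge0$, and it
solves \eqref{E:mkdv} with $\alpha=\delta$. We apply \eqref{E:id} with $h=h_D$ and
$\omega=\sinh(x/2)$. Since $s$ is concave, $0<h-1\le1/x$. Also
$$0<-h'=(h-1)(s+h-1)\le\tfrac52h(h-1).$$
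As $\omega\le x\omega'$, we get $0\le\eta\le\frac52h$, and Lemma \ref{L:lyap}
applies.

Both $v$ and $h$ have a pole at $x=0$, but the poles cancel. Indeed, $w=v-h$
satisfies $w_x+(v+h)w=u-u_*$, and
$$w\,\psi\psi_*=\int_0^x(u-u_*)\,\psi\psi_*\,dx' .$$
Since $u-u_*=O(x)$, we have $w=O(x^2)$, $w_x=O(x)$ and $w_{xx}=O(1)$ as $x\to0$.
Hence $\mathcal J\to0$ as $x\to0$. By Lemma \ref{L:lax}(c), $\mathcal J\to0$ as
$x\to\infty$ as well. Thus $E=\int_0^\infty\omega w^2$ satisfies
$$\dot E\le-cE-c\,\|u-u_*\|^2 .$$
At $t=0$ we have $|v-1/x|\le C$, so $|w|\le C$, and $w=O(e^{-rx})$ for $x\ge\ell'$.
Hence $E(0)\le Ce^{\ell'/2}$, and we finish as in Proposition \ref{P:right}.
\end{proof}

\subsection{Removal of zeros}

\begin{proposition}\label{P:zeros}
Suppose that $N(\phi)\ge1$. There is a left trajectory of \eqref{E:d} on $(0,L)$,
of duration at most $2T$, from $\phi$ to a state $\tilde\phi\in H^3(0,L)$ with
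$\tilde\phi(0)=d/2$ and $N(\tilde\phi)<N(\phi)$.
\end{proposition}

\begin{proof}
Write $N=N(\phi)$. Let $0<\sigma\le\frac1{20}$ be an absolute constant, to be fixed
in Step 1, and take $\kappa$ so large that $|\delta|\le\sigma^2/2$. For a fixed
time, write $\mathfrak q(\varphi)=\int(\varphi_x^2+u\varphi^2)$.

\medskip
\noindent\emph{Step 1. The lowest eigenvalue satisfies $\mu(t_1)=-2\sigma^2$ at some
time $t_1\le C\kappa$.}

Before scaling, the Dirichlet problem on $(0,L_1)$ has a negative eigenvalue that
does not depend on $\kappa$. Together with \eqref{E:ext}, this gives
$$-C/\kappa\le\mu(0)\le-c/\kappa^2 .$$
Consider the times up to which $\mu\ge-2\sigma^2$. At these times the Jost solution
at level $-3\sigma^2$ has no zero in $[0,\infty)$. So $v=\Psi_x/\Psi$ solves
\eqref{E:mkdv} on $x\ge0$, with $\alpha=\delta+18\sigma^2\le\frac18$. Let
$h=-\sqrt{1+3\sigma^2}$ and $w=v-h$. At $t=0$ we have $w=0$ for $x\ge\ell'$ and
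$v'+v^2=u_0+3\sigma^2\in[0,C]$. Solving this equation from right to left gives
$-C\le v\le0$. Lemma \ref{L:cutoff}, with $a=\frac12$ and $x_0=0$, now yields
$$E(t)\le16C_{1/2}+Ce^{\ell'/2-t/16}.$$
Hence there are a time $t_0\le C\kappa$ and an absolute constant $R\ge1$,
independent of $\sigma$, such that $\|w(t)\|_{L^2(R,\infty)}\le\frac14$ for
$t\ge t_0$.

Let $t\ge t_0$ and $\varphi\in H_0^1(R,\infty)$. Then
$\|\varphi_x-h\varphi\|\ge\|\varphi\|_{H^1}$ and
$\|w\varphi\|\le\frac14\|\varphi\|_{H^1}$. Therefore
$$\mathfrak q(\varphi)=\|\varphi_x-v\varphi\|^2-3\sigma^2\|\varphi\|^2
\ge\tfrac12\|\varphi\|^2 .$$
For $\varphi=(x-R)_+\theta$, the eigenvalue equation gives
$\mathfrak q(\varphi)=\mu\|\varphi\|^2+\int_R^\infty\theta^2\le1$. So
$\|\varphi\|^2\le2$, and $m(t)\le m_0:=R+2$. At least half of the mass of
$\theta^2$ then lies in $(0,2m_0)$. Since $\theta(x)^2\le x\|\theta_x\|^2$, it
follows that $\|\theta_x\|^2\ge1/(4m_0^2)$.

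We fix $\sigma$ so that $13\sigma^2\le1/(2m_0^2)$. Lemma \ref{L:ground} gives
$\dot m\le-m_0^{-2}+4\gamma m_0$. Since $0\le m\le m_0$,
$$4\int_{t_0}^t\gamma\ge(t-t_0)m_0^{-3}-1 .$$
By the same lemma, $|\mu(t)|\ge c\kappa^{-2}\exp((t-t_0)m_0^{-3})$. Thus $|\mu|$
reaches $2\sigma^2$ no later than $t_0+C\log\kappa$, which proves Step 1.

\medskip
\noindent\emph{Step 2. Changing the background.}

At time $t_1$ the Dirichlet solution $\psi$ still has $N$ positive zeros. If one of
them lies beyond $\ell$, we are done. So assume that $v=\psi_x/\psi$ is finite on
$(\ell,\infty)$ at time $t_1$.

By \eqref{E:ext} and Lemma \ref{L:poly}, $|u(t_1)|\le\Lambda^2$ with
$\Lambda=C\kappa$. The equation $v'=u-v^2$ then gives
$$-\Lambda\le v\le\Lambda+1/(x-\ell)\qquad\text{for }x>\ell .$$
Here the lower bound holds because $v$ would otherwise blow up further to the
right. Let $\zeta$ be a fixed cutoff with $\zeta=1$ for $x\le0$ and $\zeta=0$ for
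$x\ge1$, and put $\tilde v=\zeta(x-\ell')v$. Define $\tilde u_0=u(t_1)$ on
$(0,\ell']$ and $\tilde u_0=\tilde v'+\tilde v^2$ on $(\ell',\infty)$. Then
$\tilde u_0\in H^3$ vanishes for $x\ge x_0:=\ell'+1$, and
\begin{equation}\label{E:tilde}
|\tilde u_0|\le C\kappa^2 .
\end{equation}
Its Dirichlet solution has the same $N$ zeros and is constant for $x\ge x_0$.

The low eigenvalue survives this change. Choose $\chi_1^2+\chi_2^2=1$ with
$\chi_2=0$ for $x\le\ell+1$, $\chi_1=0$ for $x\ge\ell'$, and $|\chi_j'|\le C/\kappa$.
At time $t_1$,
$$\mathfrak q(\chi_1\theta)+\mathfrak q(\chi_2\theta)
=\mu+\int\big((\chi_1')^2+(\chi_2')^2\big)\theta^2<-\sigma^2 ,$$
and $\mathfrak q(\chi_2\theta)=\|(\chi_2\theta)_x-v\chi_2\theta\|^2\ge0$. So the
Dirichlet problem for $\tilde u_0$ on $(0,\ell')$ has an eigenvalue below
$-\sigma^2$. By Sturm's theorem, the Jost solution of $\tilde u_0$ at level
$-\sigma^2$ has a zero in $(0,\ell')$.

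\medskip
\noindent\emph{Step 3. A zero leaves the segment.}

Restart the clock, and let $\tilde u$ be the half-line solution with initial value
$\tilde u_0$ and background $0$. From now on, $\psi$ denotes its Dirichlet
solution, which always has $N$ positive zeros, and $\Psi$ denotes its Jost solution
at level $-\sigma^2$. We claim that $\psi$ has a zero beyond $\ell$ at some time
$t\le\tau$. Suppose that this is false.

At $t=0$ we have $\Psi=e^{-\sigma x}$ for $x\ge x_0$. By \eqref{E:tilde} and
Gronwall's inequality for $(\Psi,\Psi_x/\kappa)$, we have
$|\Psi(x,0)|\le e^{C\kappa x_0}$ for $0\le x\le x_0$. Lemma \ref{L:lax}(d) therefore
provides a zero $y$ of $\Psi(\cdot,\tau)$ such that
\begin{equation}\label{E:upper}
\int_y^\infty\Psi(x,\tau)^2\,dx\le e^{C\kappa^2}.
\end{equation}

By our assumption, $v=\psi_x/\psi$ solves \eqref{E:mkdv} with $\alpha=\delta$ on
$x\ge x_0$ for $0\le t\le\tau$. It vanishes there at $t=0$. Lemma \ref{L:cutoff},
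with $h=0$ and $a=\sigma$, gives $E(\tau)\le Ce^{3\sigma^3\tau/2}$. Let
$x_1=x_0+2\sigma^2\tau$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{E:tail}
\|v(\tau)\|_{L^1(x_1,\infty)}^2\le Ce^{-\sigma^3\tau/2}.
\end{equation}
At time $\tau$, for $x\ge x_1$, put $\beta=\sigma(4\sigma^2+\delta)$ and
$$Y_\pm=\tfrac12e^{\sigma x-\beta\tau}\big(\Psi\pm\sigma^{-1}(\Psi_x-v\Psi)\big).$$
Since $\tilde u=v_x+v^2$, equation \eqref{E:schr} becomes
$$Y_-'=vY_+,\qquad Y_+'=2\sigma Y_++vY_- .$$
By \eqref{E:jost}, $Y_-\to1$ and $Y_+\to0$ at infinity. Integrating from infinity
and using \eqref{E:tail}, we get $|Y_--1|+|Y_+|\le\frac12$ on $[x_1,\infty)$ for
large $\kappa$. Hence
$$\Psi(x,\tau)\ge\tfrac12e^{-\sigma x+\beta\tau}\qquad\text{for }x\ge x_1 .$$
In particular $y<x_1$. Since $\beta\ge\frac72\sigma^3$,
$$\int_y^\infty\Psi(x,\tau)^2\,dx\ge c\,e^{2(\beta\tau-\sigma x_1)}
\ge c\,e^{3\sigma^3\tau-C\kappa}.$$
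As $\tau=\kappa^3T$, this contradicts \eqref{E:upper} for large $\kappa$, and the
claim is proved.

We stop at a time when a zero lies beyond $\ell$, restrict $u$ and $\tilde u$ to
$(0,\ell)$, concatenate them, and undo the scaling. The duration is at most
$\kappa^{-3}(C\kappa+\tau)\le2T$.
\end{proof}

\section{The line segment problem}\label{S:segment}

It remains to join two states near the boundary layer, with control of the
dependence on $\ell$.

\begin{proposition}\label{P:local}
There are absolute constants $c$ and $C_1$ with the following property. Let
$|\delta|\le c$, $\ell\ge2$ and $\tau\ge C_1\ell$, and let $z_0,z_1\in L^2(0,\ell)$
have norm at most $e^{-C_1\ell}$. Then there is a left trajectory of \eqref{E:kdv},
of duration exactly $\tau$, from $u_*+z_0$ to $u_*+z_1$.
\end{proposition}

\begin{proof}
The function $u=u_*+z$ solves \eqref{E:kdv} when
\begin{equation}\label{E:z}
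z_t+z_{xxx}=\partial_x(Vz+G)
\end{equation}
holds with $G=3z^2$. We first treat $G\in L^2_{x,t}$ as given.

Let $S_+(t)$ be the semigroup of Lemma \ref{L:linear} for $W=V$. Let $S_-(t)$ be the
semigroup for $W=V(\ell-\cdot)$, conjugated by $x\mapsto\ell-x$. By reflection,
$S_-(\tau-t)\xi$ solves \eqref{E:z} with $G=0$. Let $\tilde z$ solve \eqref{E:z}
with the boundary conditions of \eqref{E:w} and $\tilde z(0)=0$. For any
$\xi_0,\xi_1\in L^2$, the function
$$z(t)=\tilde z(t)+S_+(t)\xi_0+S_-(\tau-t)\xi_1$$
solves \eqref{E:z} and vanishes at both endpoints. By \eqref{E:linest}, its
$x$-derivative has $L^2_t$ traces at both endpoints. The conditions $z(0)=z_0$ and
$z(\tau)=z_1$ read
$$\xi_0+S_-(\tau)\xi_1=z_0,\qquad S_+(\tau)\xi_0+\xi_1=z_1-\tilde z(\tau).$$
For $C_1$ large we have $\|S_\pm(\tau)\|\le Ke^{-c\tau}\le\frac12$, so this system
has a unique solution. We obtain a linear map $(z_0,z_1,G)\mapsto z$ with
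$$\|z\|_{X_\tau}\le CK^2\big(\|z_0\|+\|z_1\|+\|G\|_{L^2_{x,t}}\big).$$

By the Sobolev inequality,
$\|z\bar z\|_{L^2_{x,t}}\le C\|z\|_{X_\tau}\|\bar z\|_{X_\tau}$ for any
$z,\bar z\in X_\tau$, with $C$ absolute. Substituting $G=3z^2$ therefore gives a
contraction on a ball of radius $cK^{-2}$ in $X_\tau$, provided that
$\|z_0\|+\|z_1\|\le c'K^{-4}$. This holds for $C_1$ large. The fixed point gives the
required trajectory.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
As explained in \S\ref{S:overview}, it suffices to join two given states
$\phi,\phi_T\in L^2(0,L)$ by a left trajectory of \eqref{E:d} of duration $T$.

Solve \eqref{E:d} for a time $T/8$ with $u(0,t)=u(L,t)=d/2$ and $u_x(L,t)=0$, once
starting from $\phi$ and once from $\phi_T(L-\cdot)$. These solutions exist by Lemma
\ref{L:exist} applied to $u-d/2$, and they are both left and right trajectories. By
part (c) of that lemma, they end at states $\phi^1$ and $\phi^2$ in $H^3(0,L)$ that
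equal $d/2$ at both endpoints.

Apply Proposition \ref{P:zeros} at most $N(\phi^1)$ times, with its time parameter
chosen so that the total duration is at most $T/8$. This joins $\phi^1$ by a left
trajectory to a state $\phi^3\in H^3(0,L)$ with $\phi^3(0)=d/2$ and $N(\phi^3)=0$.

The states $\phi^2$ and $\phi^3$ are now fixed, and we choose a new, large $\kappa$.
Apply Proposition \ref{P:left} to $\phi^3$ and Proposition \ref{P:right} to
$\phi^2$, each with time $T/8$. Reflect the two right trajectories that lead away
from $\phi_T(L-\cdot)$. In the scaled variables we obtain two left trajectories. One
leads from $\phi_\kappa$ to $u_*+z_0$, and the other from $u_*+z_1$ to
$(\phi_T)_\kappa$, where
$$\|z_0\|+\|z_1\|\le Ce^{-c\kappa^3}.$$
Their durations add up to at most $\frac58\kappa^3T$, so the remaining time is at
least $\frac38\kappa^3T$. Since $\ell=\kappa L$, the hypotheses of Proposition
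\ref{P:local} hold for large $\kappa$. That proposition supplies a left trajectory
from $u_*+z_0$ to $u_*+z_1$ in exactly the remaining time. Concatenating the three
pieces and undoing the scaling completes the proof.
\end{proof}

\end{document}
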